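\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\s}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\cl}{\mathcal}
\newcommand{\tu}{\tilde u}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}

\title{Soliton Resolution for Bounded Wave Maps \\ on a Wormhole without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave maps into an arbitrary compact Riemannian manifold from the wormhole spacetime $\R\times\M$, where $\M=\R\times\s^2$ has the metric $dr^2+(r^2+1)d\om^2$. No symmetry is imposed, so the problem is energy--supercritical. We prove that a wave map whose derivative stays bounded in $H^3$ converges uniformly to a compact connected set of harmonic maps. If the derivative initially decays like $r^{-2}$, then the solution is the sum of a harmonic map from this set, a free wave, and an error tending to zero in energy. Soliton resolution on the wormhole was previously known only in equivariant classes. We also show that bounded wave maps on $\R^{1+3}$ with such data scatter. The main ingredient is a rigidity theorem: a bounded wave map which neither absorbs nor emits radiation is static.
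\end{abstract}

\maketitle

\section{Introduction}

Wave maps are among the simplest nonlinear waves of geometric origin. Let $N\subset\R^k$ be a compact Riemannian manifold without boundary, embedded isometrically, and let $(\M,g)$ be a Riemannian three--manifold. A map $U:I\times\M\to N$ is a \emph{wave map} if
\begin{align}\label{wm}
\Box_gU\perp T_UN,\qquad \Box_g:=\p_t^2-\Delta_g .
\end{align}
The static solutions are the harmonic maps. With $\p=(\p_t,\nabla)$, the conserved energy is
\[
E(U)=\int_\M e\,d\mathrm{vol}_g,\qquad e:=\tfrac12|\p U|^2 .
\]
Our main example is the \emph{wormhole}
\[
\M=\R\times\s^2,\qquad g=dr^2+(r^2+1)\,d\om^2,
\]
which has two asymptotically Euclidean ends joined by a throat at $r=0$. Unlike $\R^3$, it carries many nonconstant harmonic maps of finite energy.

The soliton resolution conjecture predicts that a solution which does not become singular separates into a coherent part and free radiation. Bizo\'n and Kahl \cite{BK} proposed equivariant wave maps from the wormhole to $\s^3$ as a test of this prediction. Rodriguez \cite{R1,R2} proved that all such maps of finite energy scatter to the unique equivariant harmonic map of their degree. Under equivariance, \eqref{wm} is a scalar equation in $1+1$ dimensions and the throat prevents concentration. The purpose of this paper is to remove the symmetry and the restriction on the target.

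Without symmetry, nothing stops a solution from concentrating at a point. On $\R^{1+3}$ this happens in finite time \cite{Sh}, and it is stable under nonsymmetric perturbations \cite{DM}. One expects the same on the wormhole. The conjecture should therefore be posed for solutions which neither blow up nor grow up.

\begin{defn}\label{bdd}
A $C^2$ wave map on $I\times\M$ is \emph{bounded} if $\sup_{t\in I}\|\p U(t)\|_{H^3(\M)}<\infty$.
\end{defn}

A bounded wave map has a limit in $N$ at each end, and this limit does not depend on time. Our main result is the following.

\begin{thm}\label{t1}
Let $\M$ be the wormhole and let $U:[0,\infty)\times\M\to N$ be a bounded wave map.
\begin{enumerate}
\item There is a set $\Omega$ of finite energy harmonic maps $\M\to N$, compact and connected in the uniform topology, and there are $Q_t\in\Omega$ such that
\[
\|U(t)-Q_t\|_{C^1(\M)}+\|\p_tU(t)\|_{L^\infty(\M)}\to0\quad\text{as }t\to\infty .
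\]
\item If moreover $|\p U(0)|\lesssim\la r\ra^{-2}$, then there is a finite energy solution $\varphi_L:\R\times\M\to\R^k$ of $\Box_g\varphi_L=0$ such that
\[
\p U(t)=(0,\nabla Q_t)+\p\varphi_L(t)+o_{L^2(\M)}(1)\quad\text{as }t\to\infty .
\]
\end{enumerate}
\end{thm}

To prove this we must understand what can happen far from the throat. This gives a second theorem.

\begin{thm}\label{t2}
Theorem \ref{t1} also holds for $\M=\R^3$, with $\Omega$ consisting of one constant map. In particular, bounded wave maps on $[0,\infty)\times\R^3$ with $|\p U(0)|\lesssim\la x\ra^{-2}$ scatter.
\end{thm}

\begin{cor}\label{c1}
\begin{enumerate}
\item Every time--periodic wave map with $\p U\in C_tH^3$ is static on the wormhole and constant on $\R^{1+3}$, whatever the compact target.
\item In Theorem \ref{t1}, $Q_t$ is independent of $t$ if the finite energy harmonic maps with the same end values as $U$ are isolated in the uniform topology. This holds if $N$ has nonpositive sectional curvature, and then $Q_t=\sigma(\arctan r)$ for a geodesic $\sigma$.
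\end{enumerate}
\end{cor}

We stress three limitations. Boundedness is a hypothesis, so Theorem \ref{t1} does not contain the unconditional equivariant theorems of \cite{R1,R2}. The decay in part (2) is used only to construct the radiation, and we do not know how to remove it. Finally, we do not claim that $\Omega$ is always a single map. Without symmetry harmonic maps come in continuous families, and for the quintic wave equation solutions can drift forever along such a family \cite{CHS1}.

The earlier large data theorems of this kind for three--dimensional wave maps assume equivariance. Besides \cite{R1,R2}, they cover the exterior of a ball \cite{KLS,KLLS} and, under a bound on the critical norm, Minkowski space \cite{DL}. The same is true for the related Adkins--Nappi and Skyrme models \cite{LR,Je}. Without symmetry, the closest results concern the energy--critical focusing wave equation. Resolution along one sequence of times was proved in \cite{DJKM}. Chen, Holmer and Shen \cite{CHS2} recently extended it to subsequences of arbitrary sequences in dimension three, and showed that solutions with the compactness property are traveling waves. To our knowledge, Theorem \ref{t1} is the first soliton resolution theorem for wave maps in three space dimensions without symmetry.

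The method of \cite{R1} does not extend to our setting. We cannot linearize, because the harmonic maps are unknown and may be unstable. The throat traps null geodesics. The exceptional space in the exterior energy estimates becomes infinite--dimensional. There could also be localized solutions which leave the throat and move through an end.

Our proof has three steps. First, the null structure and the energy flux show that the nonlinear term in Kirchhoff's formula has short memory. Limits of translates of $U$ therefore equal both the retarded and the advanced potential of their own nonlinearity; we call such solutions nonradiative. Second, if $\R^{1+3}$ carries a nonconstant nonradiative solution, then one of least energy is localized along a timelike curve. Third, a localized nonradiative solution is static: its time differences decay faster than every power of $r$, and then vanish by a Carleman estimate.

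Several tools are borrowed. The minimal element and the control of its center by the momentum come from Kenig and Merle \cite{KM}. The use of the flux in Kirchhoff's formula follows Eardley and Moncrief \cite{EM}. Comparing the two Duhamel formulas is familiar from \cite{Tao,KV}. The factorized Morawetz identity is taken from Kowalczyk, Martel and Mu\~noz \cite{KMM}. The Carleman weight is that of Alexakis, Schlue and Shao \cite{ASS}; we include a short proof of the estimate because we need it all the way to the throat.

The paper is organized as follows. Section 2 proves a radiation condition for the flat wave equation. Section 3 reduces each end to Minkowski space and contains the estimates on light cones. Section 4 constructs the minimal element. Section 5 proves the rigidity theorem and the main results. Throughout we fix
\[
\gamma=\tfrac{19}{20},\qquad \eta=\tfrac1{50},\qquad\text{so that}\quad \tfrac85\gamma=\tfrac32+\eta .
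\]
Implicit constants may depend on $N$, on the bound in Definition \ref{bdd} and on the constants in the hypotheses, but never on time.

\section{A Radiation Condition for the Free Wave Equation}

Let $\Box=\p_t^2-\Delta$ on $\R^{1+3}$. The advanced and retarded potentials of a source $F$ are
\[
G_\pm F(t,x)=\frac1{4\pi}\int_{\R^3}\frac{F(t\pm|x-y|,y)}{|x-y|}\,dy .
\]
A \emph{free wave} is a solution of $\Box z=0$ with $z(0)\in L^6$ and $\p z(0)\in L^2$. If its data at time $t_0$ are supported in $|x-x_0|\le\rho$, then
\begin{align}\label{conf}
\|(t-t_0)\nabla z+(x-x_0)\p_tz\|_{L^2}\lesssim\rho\|\p z\|_{L^2}.
\end{align}
Indeed, for $(t_0,x_0)=0$ the function $t\p_iz+x_i\p_tz$ solves the wave equation with data $(x_i\p_tz,\operatorname{div}(x_i\nabla z))$, and the $L^2\times\dot H^{-1}$ norm is conserved. By \eqref{conf}, Huygens' principle and density, every free wave satisfies
\begin{align}\label{free}
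\Big\|\nabla z+\frac x{|x|}\p_tz\Big\|_{L^2}+\|\p z\|_{L^2(|x|\le R)}\to0\quad\text{as }t\to\infty .
\end{align}
If $\p z(0)\in H^1$, then also $\|z(t)\|_{L^\infty}\to0$, again by density.

A \emph{world line} is a curve $\xi:\R\to\R^3$ with Lipschitz constant $\nu<1$. We write
\[
d(t,x)=1+|x-\xi(t)| .
\]
For fixed $(t,x)$, the functions
\[
\phi_\pm(s)=s-|x-\xi(t\pm s)|,\qquad s\in\R,
\]
increase with slope between $1-\nu$ and $1+\nu$. Each has a unique zero $s_\pm\simeq|x-\xi(t)|$. Define unit vectors $n_\pm$ by $x-\xi(t\pm s_\pm)=s_\pm n_\pm$. When $\xi=0$, both equal $x/|x|$.

\begin{ppn}\label{rad}
Suppose that $\sup_t\|F(t)\|_{L^2(d\ge\rho)}\lesssim\rho^{-3/2-\eta}$ for $\rho\ge1$. Then for $R\ge1$,
\begin{align}\label{somm}
\sup_t\|\nabla G_\pm F\mp n_\pm\p_tG_\pm F\|_{L^2(d\ge R)}\lesssim R^{-1/2}.
\end{align}
If in addition $G_+F=G_-F$, then $\sup_t\|\p G_\pm F\|_{L^2(d\ge R)}\lesssim R^{-1/2}$.
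\end{ppn}

\begin{proof}
By symmetry we treat $G_-$. It suffices to fix $t$ and work on the annulus $A=\{R\le d<2R\}$. For $\rho=1,2,4,\dots$ and $j\in\mathbb Z$, put $t_j=j\rho$ and $x_j=\xi(t_j)$. Let $z_{\rho,j}$ be the retarded potential of the restriction of $F$ to $\{\rho\le d<2\rho,\ t_j\le t<t_j+\rho\}$. The energy inequality gives
\[
\|\p z_{\rho,j}(t)\|_{L^2}\lesssim\rho^{-1/2-\eta}.
\]
By Huygens' principle, $z_{\rho,j}(t,x)\ne0$ forces $|\phi_-(t-t_j)|\le4\rho$. Hence on its support
\begin{align}\label{supp}
t-t_j=s_-+O(\rho),\qquad x-x_j=s_-n_-+O(\rho).
\end{align}
Thus, for fixed $\rho$, the supports have bounded overlap and only $O(1+R/\rho)$ of them meet $A$. In particular the series $\sum z_{\rho,j}$ and its first derivatives converge in $L^2(A)$.

Let $c>0$ be small. The terms with $\rho>cR$ contribute $O(R^{-1/2-\eta})$ to \eqref{somm}. If $\rho\le cR$ and the support meets $A$, then $t\ge t_j+\rho$. From time $t_j+\rho$ on, $z_{\rho,j}$ is a free wave whose data are supported in $|x-x_j|\le4\rho$. So \eqref{conf} and \eqref{supp} give
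\[
\|\nabla z_{\rho,j}+n_-\p_tz_{\rho,j}\|_{L^2(A)}\lesssim\frac\rho R\,\rho^{-1/2-\eta}.
\]
Summing in $j$ by almost orthogonality gives $(R/\rho)^{1/2}R^{-1}\rho^{1/2-\eta}=R^{-1/2}\rho^{-\eta}$. This is summable in $\rho$, and \eqref{somm} follows.

For the last claim it suffices to show that $|n_++n_-|\ge1-\nu$. This follows by taking lengths in
\[
(s_++s_-)n_-=\xi(t+s_+)-\xi(t-s_-)+s_+(n_++n_-).\qedhere
\]
\end{proof}

\section{Reduction to Minkowski Space and Estimates on Light Cones}

We treat the two backgrounds together. Put $a=1$ for the wormhole and $a=0$ for $\R^3$, so that
\[
g=dr^2+\varrho^2d\om^2,\qquad\varrho=(r^2+a^2)^{1/2}.
\]
We work on one end at a time, say $r>0$, with coordinates $x=r\om$. In this section $U$ is a bounded wave map on $I\times\M$, where $I=[0,\infty)$ or $I=\R$.

\subsection{The equation on an end}

By \eqref{wm}, all spacetime derivatives of $U$ of order one to four belong to $L^\infty_tL^2_x$. By Sobolev embedding, $U$ is bounded in $C^{2,1/2}$ of spacetime. Moreover, there is $p\in N$, independent of time, such that $U-p\in L^\infty_tL^6_x$ on the end.

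Using cutoff functions, choose a smooth embedding $\Phi$ of $N$ into a Euclidean space $T_pN\times\R^{k'}$ which equals $(\exp_p^{-1},0)$ near $p$. Set $u=\Phi(U)$. The Hessian of $\Phi$ vanishes at $p$, so \eqref{wm} gives
\begin{align}\label{ueq}
\Box_gu=B_{ij}(u)\big(\p_tu^i\p_tu^j-g(\nabla u^i,\nabla u^j)\big),\qquad B(0)=0,
\end{align}
where $B$ is smooth, compactly supported and symmetric in $i,j$. Also $|u|\simeq|U-p|$, $|\p u|\simeq|\p U|$, and
\begin{align}\label{ecomp}
2e=|\p u|^2+O(|u||\p u|^2).
\end{align}
On any spacetime cylinder $K$ of height and radius at least one, interpolation with the $C^{2,1/2}$ bound gives
\begin{align}\label{interp}
\|\p u\|_{L^\infty(K)}\lesssim\|u\|_{L^\infty(K)}^{3/5}.
\end{align}

On the wormhole, let $\chi(r)$ be a smooth cutoff equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. On $\R^3$ let $\chi=1$. Regard $\tu=\chi u$ as a function on $I\times\R^3$, and write
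\[
\Box\tu=F=\chi\Box_gu+\cl R .
\]
For $t\notin I$ we set all sources equal to zero. If $a=0$, then $\cl R=0$. If $a=1$, then $\cl R$ is supported in $r\ge1$ and
\begin{align}\label{err}
|\cl R|\lesssim\la x\ra^{-2}(|\p^2u|+|\p u|)+\mathbf 1_{1\le r\le2}.
\end{align}
By \eqref{ueq} we have $|\chi\Box_gu|\le4\pi|\tu|\,\mathfrak q$, where
\[
\mathfrak q=C\,\mathbf 1_{\operatorname{supp}\chi}\max_{i,j}\big|\p_tu^i\p_tu^j-g(\nabla u^i,\nabla u^j)\big| .
\]
On the future and past light cones of $(t,x)$, parametrized by $y\in\R^3$, we define the measures
\[
d\mu^\pm_{t,x}=\frac{\mathfrak q(t\pm|x-y|,y)}{|x-y|}\,dy .
\]

\subsection{Estimates on light cones}

The following proposition expresses the short memory of the nonlinearity. We write $\|\mu\|$ for total mass.

\begin{ppn}\label{cone}
For every $(t,x)\in I\times\R^3$, every interval $J\subset(0,\infty)$ and every $S\ge1$,
\begin{align}
\mu^\pm_{t,x}(|x-y|\in J)&\lesssim\Big(\int_Js^{-2}ds\Big)^{1/2},\label{k1}\\
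\|\mu^\pm_{t,x}\|&\lesssim S^{-1/2}+S^2\sup_{|x-y|\le S}|\p u(t\pm|x-y|,y)|^2,\label{k2}\\
|G_\pm F(t,x)|&\le Ca\la x\ra^{-\gamma}+\int|\tu|\,d\mu^\pm_{t,x},\label{k3}\\
\int_{|x-y|\ge S}\frac{|F(t\pm|x-y|,y)|}{|x-y|}\,dy&\lesssim S^{-1/2}.\label{k4}
\end{align}
\end{ppn}

\begin{proof}
The map $\pi(r,\om)=\max(r,0)\,\om$ is $1$--Lipschitz from $\M$ to $\R^3$. So for $L>0$ the function
\[
\tau(y)=t\pm\min(|x-\pi(y)|,L)
\]
satisfies $|\nabla\tau|_g\le1$, and it is locally constant outside a compact set. We choose $L$ so that $\tau$ takes values in $I$. The conservation law $\p_te=\operatorname{div}\la\p_tU,\nabla U\ra$ shows that the energy on the graph $t=\tau$ equals $E(U)$:
\[
\int_\M\mathfrak f^2\,d\mathrm{vol}_g=2E(U),\qquad
\mathfrak f^2:=\Big(|\nabla U+\p_tU\,\nabla\tau|_g^2+(1-|\nabla\tau|_g^2)|\p_tU|^2\Big)\Big|_{t=\tau}.
\]
With $X^i=\nabla u^i+\p_tu^i\nabla\tau$ we have the identity
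\[
g(\nabla u^i,\nabla u^j)-\p_tu^i\p_tu^j=g(X^i,\nabla u^j)-\p_tu^i\,g(\nabla\tau,X^j)-(1-|\nabla\tau|_g^2)\,\p_tu^i\p_tu^j .
\]
Hence $\mathfrak q\lesssim\mathfrak f\,|\p u|$ on the graph.

Let $\Sigma_s=\{y:|y-x|=s\}$. The divergence theorem and Hardy's inequality give $\|f\|_{L^2(\Sigma_s)}\lesssim\|f\|_{H^1}$, uniformly in $x$ and $s$. So $\p u$ and $\p^2u$ are bounded in $L^2(\Sigma_s\cap\operatorname{supp}\chi)$ at all times. The Cauchy--Schwarz inequality now gives \eqref{k1}. Together with $\mathfrak q\lesssim|\p u|^2$, this gives \eqref{k2}.

For the error term, \eqref{err} and the trace bound give
\[
\int_{\Sigma_s}|\cl R|\lesssim\|\la y\ra^{-2}\|_{L^2(\Sigma_s)}\lesssim
\begin{cases}s\la x\ra^{-2}&\text{if }s\le\la x\ra/2,\\ \la s-|x|\ra^{-1}&\text{for all }s.\end{cases}
\]
The second bound holds because $\Sigma_s\cap\{|y|\le\rho\}$ has area $O(\rho^2)$ and is empty if $\rho<|s-|x||$. Integrating against $ds/s$ gives $|G_\pm\cl R|\lesssim\la x\ra^{-1}\log(2+|x|)$. By Cauchy--Schwarz, the part $s\ge S$ of this integral is $O(S^{-1/2})$. With \eqref{k1}, this proves \eqref{k3} and \eqref{k4}.
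\end{proof}

\begin{lem}\label{rep}
Let $I=[0,\infty)$. There are free waves $z_\pm$ with $\p z_\pm(0)\in H^1$ such that
\[
\tu=z_-+G_-F=z_++G_+F\qquad\text{for }t\ge0 .
\]
\end{lem}

\begin{proof}
Let $z^T$ be the free wave with the same data as $\tu$ at time $T$. We take $z_-=z^0$. For $0\le t\le T$ we have $\tu=z^T+G_+(\mathbf 1_{t\le T}F)$, and the last term converges pointwise to $G_+F$ by \eqref{k4}. Since $\p z^T(0)$ is bounded in $H^1$, we may take for $z_+$ a weak limit of $z^T$. Pointwise evaluation is continuous in this norm, so the identity passes to the limit.
\end{proof}

\subsection{Decay away from a world line}

Smallness far from a world line improves by itself to a rate.

\begin{lem}\label{decay}
Let $\xi$ be a world line, with $\xi=0$ if $a=1$. Suppose that $\sup_{d\ge R}|\tu|\to0$ as $R\to\infty$, and that $|\tu-G_-F|\lesssim d^{-\gamma}$. Then
\begin{align}\label{dec}
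|\tu|\lesssim d^{-\gamma},\qquad|\p\tu|\lesssim d^{-3\gamma/5},\qquad\sup_t\|F(t)\|_{L^2(d\ge\rho)}\lesssim\rho^{-3/2-\eta}.
\end{align}
\end{lem}

\begin{proof}
Let $D=d(t,x)$ and $\mu=\mu^-_{t,x}$. By \eqref{interp} and \eqref{k2}, $\|\mu\|\to0$ uniformly as $D\to\infty$. At a point of the past cone where $d\le\rho$ we have $|\phi_-(|x-y|)|\le\rho$. For $\rho\le cD$, this confines $|x-y|$ to an interval of length $O(\rho)$ around $s_-\simeq D$. Thus $\mu(d\le\rho)\lesssim\rho^{1/2}/D$ by \eqref{k1}. Summing over dyadic $\rho$, we find
\[
\int d^{-\gamma}d\mu\lesssim D^{-\gamma}\|\mu\|+D^{-1}\sum_\rho\rho^{1/2-\gamma}=o(D^{-\gamma}).
\]
For $\e>0$, let $K_\e=\sup|\tu|/(d^{-\gamma}+\e)$, which is finite. By \eqref{k3}, there is $R_*$ independent of $\e$ such that
\[
|\tu|\le Cd^{-\gamma}+\tfrac12K_\e(d^{-\gamma}+\e)\qquad\text{where }d\ge R_* .
\]
Since $\tu$ is bounded where $d\le R_*$, we get $K_\e\lesssim1$. Letting $\e\to0$ proves the first bound. The second follows from \eqref{interp}. The third follows from $|F|\lesssim|\tu||\p u|^2+|\cl R|$, the energy bound and \eqref{err}.
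\end{proof}

\section{Small Data Theory and Concentration--Compactness}

\begin{defn}
A bounded wave map on $\R\times\M$ is \emph{nonradiative} if $\tu=G_+F=G_-F$ on each end.
\end{defn}

These solutions describe the long time behavior of all bounded ones.

\begin{lem}\label{lim}
Let $U$ be a bounded wave map on $[0,\infty)\times\M$ and let $t_n\to\infty$.
\begin{enumerate}
\item A subsequence of $U(t_n+\cdot,\cdot)$ converges in $C^2_{loc}$ to a nonradiative wave map on $\R\times\M$.
\item If $|x_n|\to\infty$ in one end, a subsequence of $U(t_n+\cdot,x_n+\cdot)$ converges in $C^2_{loc}$ to a nonradiative wave map on $\R^{1+3}$, equal to $p$ at infinity.
\end{enumerate}
Moreover, the set $\cl N$ of nonradiative wave maps on $\R^{1+3}$ with a given value $p$ at infinity and a given bound on $\sup_t\|\p U\|_{H^3}$ is translation invariant and compact in $C^2_{loc}$.
\end{lem}

\begin{proof}
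In each case the $C^{2,1/2}$ bound gives a subsequence converging in $C^2_{loc}$. The limit is a wave map, and it inherits the $H^3$ and $L^6$ bounds by lower semicontinuity. The sources converge locally uniformly. In case (2), $\cl R$ tends to zero and the metric becomes flat. By \eqref{k4}, the potentials converge pointwise. The free waves of Lemma \ref{rep} tend to zero in $L^\infty$, so they disappear in the limit.
\end{proof}

The main result of this section is the existence of a localized minimal element.

\begin{ppn}\label{crit}
Suppose that $\R^{1+3}$ carries a nonconstant nonradiative wave map. Then there is such a map, together with a world line $\xi$, for which
\begin{align}\label{loc}
|u|\lesssim d^{-\gamma},\qquad\sup_t\|\p u(t)\|_{L^2(d\ge R)}\lesssim R^{-1/2}.
\end{align}
Moreover $\xi(t)/t\to\mathbf v$ as $t\to\pm\infty$, for some $|\mathbf v|<1$.
\end{ppn}

\subsection{Small data theory}

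\begin{lem}\label{gap}
There is $\delta_0>0$ such that every nonconstant $U\in\cl N$ satisfies $\|\p u(t)\|_{L^\infty}>\delta_0$ for all $t$.
\end{lem}

\begin{proof}
By \eqref{interp} and \eqref{k2}, there are $\delta>0$ and $S\ge1$ with the following property. If $|u|\le2\delta$ on the slab between the times $t$ and $t\pm S$, then $\|\mu^\pm_{t,x}\|\le1/4$ for all $x$. Increasing $S$, we may also assume that the integral in \eqref{k4} is at most $\delta/2$.

Suppose that $|u|\le\delta$ on $[-S,0]\times\R^3$. As long as $|u|\le2\delta$ on $[-S,t]\times\R^3$, the identity $u=G_-F$ gives $|u(t,x)|\le\frac14(2\delta)+\frac\delta2=\delta$. By continuity, $|u|\le\delta$ for all $t\ge0$. Now the identity $u=G_+F$ gives
\[
\sup_{t\ge0}\|u(t)\|_{L^\infty}\le\tfrac14\sup_{t\ge0}\|u(t)\|_{L^\infty}.
\]
So $u=0$ for $t\ge0$, and $u\equiv0$ by conservation of energy. Thus for a nonconstant element of $\cl N$, every slab of length $S$ contains a point where $|u|>\delta$.

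If the lemma fails, then after translations there are $U_n\in\cl N$ and $t_n\in[-S,0]$ with $\|\p u_n(0)\|_{L^\infty}\to0$ and $|u_n(t_n,0)|>\delta$. A limit has zero energy and belongs to $L^6$, so it vanishes. This is a contradiction.
\end{proof}

\subsection{Concentration--compactness}

We first recall how the momentum $\mathbf P=-\int\la\p_tU,\nabla U\ra\,dx$ controls the motion of a localized solution. Fix a radial cutoff $\zeta$ equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

\begin{lem}\label{com}
Let $U$ be a nonconstant $C^2$ wave map on $\R^{1+3}$ with finite energy $E$. Suppose that for some curve $x(t)$,
\[
m(R):=\sup_t\int_{|x-x(t)|\ge R}e\,dx\to0\quad\text{as }R\to\infty .
\]
Then $\mathbf v=\mathbf P/E$ satisfies $|\mathbf v|<1$, and
\begin{align}\label{center}
|x(t)-x(t')-(t-t')\mathbf v|\lesssim\int_0^{C\la t-t'\ra}m(\rho)\,d\rho .
\end{align}
\end{lem}

\begin{proof}
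For a unit vector $\om$ we have $E-\om\cdot\mathbf P=\frac12\int\big(|\p_tU+\om\cdot\nabla U|^2+|\om\times\nabla U|^2\big)$. If this vanishes, then $U(t)$ depends only on $\om\cdot x$, and finite energy forces $U$ to be constant. So $|\mathbf v|<1$.

Normalize $t'=0$ and $x(0)=0$, and choose $R_0$ with $m(R_0)<E/2$. Finite speed of propagation gives $|x(s)|\le|s|+2R_0$. For $L\ge2(|t|+2R_0)$, put
\[
X_L(s)=\int\zeta(x/L)\,x\,e(s,x)\,dx .
\]
For $|s|\le|t|$, local conservation of energy gives
\begin{align}\label{XL}
X_L'(s)=\mathbf P+O(m(L/2)).
\end{align}
Also $|X_L(s)-Ex(s)|\lesssim\int\min(|x-x(s)|,L)\,e\,dx\le\int_0^Lm$. Taking $L=2(|t|+2R_0)$ proves \eqref{center}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Choose $\cl N$ so that it contains a nonconstant map, and let $E_*$ be the infimum of the energies of such maps. By Lemma \ref{gap}, we may translate a minimizing sequence so that $|\p u_n(0,0)|\ge\delta_0$. Its limit $U\in\cl N$ is nonconstant and has energy $E_*$.

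For each $t$, choose $x(t)$ with $|\p u(t,x(t))|\ge\delta_0$. We claim that $m(R)\to0$. Otherwise there are $\e>0$ and times $t_n$ at which the energy in $|x-x(t_n)|\ge n$ is at least $\e$. A limit of $U(t_n+\cdot,x(t_n)+\cdot)$ is then a nonconstant element of $\cl N$ with energy at most $E_*-\e$, which is impossible.

By Lemma \ref{com}, $x(t)-x(t')=(t-t')\mathbf v+o(|t-t'|)$ uniformly as $|t-t'|\to\infty$. So the piecewise linear interpolation of $x(t)$ with a large fixed step is a world line $\xi$. It stays at bounded distance from $x(t)$, and $\xi(t)/t\to\mathbf v$.

The Sobolev inequality outside a ball gives $\sup_t\|u\|_{L^6(d\ge R)}\to0$. Since $u$ is Lipschitz, $\sup_{d\ge R}|u|\to0$. Lemma \ref{decay} and Proposition \ref{rad} now give \eqref{loc}.
\end{proof}

\section{Rigidity Theorem}

We prove two rigidity statements. The first concerns solutions localized at a fixed center.

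\begin{ppn}\label{static}
Let $a\in\{0,1\}$, and let $u$ solve \eqref{ueq} on $\R\times\{r>0\}$. Suppose that $u$ is bounded in $C^{2,1/2}$ and that
\begin{align}\label{hyp}
|u|\lesssim\la r\ra^{-\gamma},\qquad\sup_t\|\p u(t)\|_{L^2(r\ge R)}\lesssim R^{-1/2}\quad\text{for }R\ge1 .
\end{align}
Then $\p_tu=0$.
\end{ppn}

The second shows that the minimal element of Section 4 does not exist.

\begin{ppn}\label{flat}
Every nonradiative wave map on $\R^{1+3}$ is constant.
\end{ppn}

\subsection{Proof of Proposition \ref{static}}

For $0<h\le1$ put
\[
w(t)=u(t+h)-u(t),\qquad v=\varrho w .
\]
All estimates in Steps 1--3 are uniform in $h$. Define
\[
\cl L=\p_t^2-\p_r^2-\varrho^{-2}\Delta_\om,\qquad|Dv|^2=|\p_tv|^2+|\p_rv|^2+r^{-2}\big(|\nabla_\om v|^2+|v|^2\big),
\]
and let $\|\cdot\|_\rho$ be the norm of $L^2(r\ge\rho;\,dr\,d\om)$. Then $\varrho\,\Box_gw=\cl Lv+a^2\varrho^{-4}v$. For $\rho\ge1$, the Hardy and Sobolev inequalities give
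\[
\|Dv\|_\rho\simeq\|\p w\|_{L^2(r\ge\rho)}\gtrsim\|w\|_{L^6(r\ge\rho)} .
\]
By \eqref{interp} and \eqref{hyp}, $|\p u|\lesssim\la r\ra^{-3\gamma/5}$. Subtracting the equations \eqref{ueq} at times $t+h$ and $t$, we obtain
\begin{align}\label{weq}
|\Box_gw|\lesssim\la r\ra^{-3/2-\eta}|\p w|+|\p u|^2|w| .
\end{align}
In $r\ge\rho$ we have
\[
\big\||\p u|^2\big\|_{L^3}\le\|\p u\|_{L^\infty}^{4/3}\|\p u\|_{L^2}^{2/3}\lesssim\rho^{-4\gamma/5-1/3}\le\rho^{-1-\eta}.
\]
Therefore
\begin{align}\label{short}
\|\cl Lv(t)\|_\rho\lesssim\rho^{-1-\eta}\|Dv(t)\|_\rho,\qquad\|Dv(t)\|_\rho\lesssim\rho^{-1/2}.
\end{align}
We will improve the last exponent indefinitely. The high and the low spherical harmonics need different arguments.

\subsubsection{Step 1: High spherical harmonics}

The next lemma concerns an arbitrary $C^2$ function $v$. Its hypotheses are local, so that it can also be used with a slowly moving center.

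\begin{lem}\label{high}
Let $\beta\ge1/2$, let $\ell_0$ be an integer with $\ell_0+\frac12\ge\beta+\frac\eta2$, and let $R$ be large. Suppose that $v$ is orthogonal to the spherical harmonics of degree less than $\ell_0$, and that
\[
\|Dv(t)\|_\rho\lesssim\rho^{-\beta},\qquad\|\cl Lv(t)\|_\rho\lesssim\rho^{-1-\beta-\eta}\qquad\text{for }|t|\le R^2,\ \rho\ge(\log R)^2 .
\]
Then $\|Dv(0)\|_{L^2(R\le r\le2R;\,dr\,d\om)}\lesssim R^{-\beta-\eta/16}$.
\end{lem}

\begin{proof}
Put $q=2\beta+\eta/2$, so that $q<2\ell_0+1$. For a small $\e>0$ independent of $R$, define $b$ by $b(0)=0$ and
\[
b'(r)=(r/R)^q\big(1+(r/R)^\e\big)^{-(q+1/2)/\e}\simeq\min\big\{(r/R)^q,(r/R)^{-1/2}\big\}.
\]
The exponent $\kappa=rb''/b'$ satisfies $-\frac12\le\kappa\le q$ and $|r\kappa'|\lesssim\e$. Consequently
\begin{align}\label{wt}
\frac{rb'}{q+1}\le b\le2rb',\qquad(\log b')''\ge-\frac{q+C\e}{r^2},\qquad|b'''|\lesssim\frac{b'}{r^2}.
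\end{align}
Let $f$ be compactly supported in $\R\times\{r\ge R_1\}$ and orthogonal to the same harmonics as $v$. We claim that if $R_1$ is large, independently of $R$, then
\begin{align}\label{mor}
\int b'|Df|^2\lesssim\int b'r^2|\cl Lf|^2 ,
\end{align}
where the integrals are taken with respect to $dt\,dr\,d\om$. With $\psi=\sqrt{b'}f$, integration by parts gives
\begin{align*}
\int\cl Lf\cdot\big(b\,\p_rf+\tfrac12b'f\big)&=\int b'|\p_rf|^2-\tfrac14b'''|f|^2+\frac{rb}{\varrho^4}|\nabla_\om f|^2\\
&=\int|\p_r\psi|^2+\tfrac14(\log b')''|\psi|^2+\frac{rb}{\varrho^4b'}|\nabla_\om\psi|^2 .
\end{align*}
We use \eqref{wt}, Hardy's inequality $\int|\p_r\psi|^2\ge\frac14\int r^{-2}|\psi|^2$, and $\int|\nabla_\om\psi|^2d\om\ge\ell_0(\ell_0+1)\int|\psi|^2d\om$. Up to errors of size $\e+R_1^{-2}$, the resulting coefficient of $r^{-2}|\psi|^2$ is
\[
\frac14-\frac q4+\frac{\ell_0(\ell_0+1)}{q+1}=\frac{(2\ell_0+1)^2-q^2}{4(q+1)}>0 .
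\]
So for small $\e$ and large $R_1$, the right side controls $\int b'(|Df|^2-|\p_tf|^2)$. Pairing $\cl Lf$ with $b'f$ then controls $\int b'|\p_tf|^2$. The Cauchy--Schwarz inequality gives \eqref{mor}.

Let $T=R^{1+\eta/4}$ and $R_0=(\log R)^2$. Apply \eqref{mor} to
\[
f=\zeta(2t/T)\,\zeta(2r/T)\,\big(1-\zeta(r/R_0)\big)\,v .
\]
On its support, $r|\cl Lf|\lesssim r|\cl Lv|+(r/T+\mathbf 1_{r\le2R_0})|Dv|$. Summing over dyadic $\rho\in[R_0,T]$, we bound the right side of \eqref{mor} by
\begin{align*}
T\sum_\rho b'(\rho)\rho^{-2\beta}\Big(\rho^{-2\eta}+\frac{\rho^2}{T^2}\Big)+Tb'(R_0)R_0^{-2\beta}
&\lesssim TR^{-q}\log R+R^{1-2\beta}(R/T)^{1/2}\\
&\lesssim R^{1-2\beta-\eta/8}.
\end{align*}
Here we used $\beta\ge1/2$ for the terms with $\rho\ge R$. On the box $K=\{|t|\le R,\ R/2\le r\le4R\}$ we have $f=v$ and $b'\simeq1$. The energy inequality for $\cl L$, applied to $v$ times a cutoff adapted to $K$, now gives
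\[
\|Dv(0)\|_{L^2(R\le r\le2R)}\lesssim R^{-1/2}\|Dv\|_{L^2(K)}+R\sup_{|t|\le R}\|\cl Lv(t)\|_{R/2}\lesssim R^{-\beta-\eta/16}.\qedhere
\]
\end{proof}

\subsubsection{Step 2: Low spherical harmonics}

For a low harmonic, the obstruction to faster decay is the static solution $r^{-\ell}$. A time difference does not contain it.

\begin{lem}\label{low}
Let $\beta\ge1/2$, and let $\ell\ge0$ satisfy $\ell+\frac12<\beta+\eta$. Let $v(t,r)$ be a $C^2$ solution of
\[
\p_t^2v-\p_r^2v+\frac{\ell(\ell+1)}{r^2}v=f\qquad\text{on }\R\times[1,\infty),
\]
with $\sup_t\|Dv\|_\rho\lesssim\rho^{-\beta}$ and $\sup_t\|f\|_\rho\lesssim\rho^{-1-\beta-\eta}$. Suppose that for each $r$, the function $v(\cdot,r)$ is bounded and $T^{-1}\int_0^Tv\,dt\to0$ as $T\to\infty$. Then $\sup_t\|Dv\|_\rho\lesssim\rho^{-\beta-\eta}$.
\end{lem}

\begin{proof}
Put $\lambda=\beta+\eta-\frac12>\ell$. The operator
\[
\cl Kf(t,r)=\frac12\int_r^\infty\int_{|t'-t|\le s-r}f(t',s)\,dt'\,ds
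\]
inverts $\p_r^2-\p_t^2$. It has a positive kernel, and $\cl K(r^{-\lambda-2})=r^{-\lambda}/(\lambda(\lambda+1))$. Also
\[
|\cl Kf|\lesssim\int(r+|t'|)^{-1/2-\beta-\eta}dt'\lesssim r^{-\lambda}.
\]
Since $\ell(\ell+1)<\lambda(\lambda+1)$, the contraction principle gives a solution of
\[
v^*=\cl Kf^*,\qquad f^*:=\ell(\ell+1)r^{-2}v^*-f,\qquad|v^*|\lesssim r^{-\lambda}.
\]
We have $(\p_r\pm\p_t)v^*=-\int_0^\infty f^*(t\mp s,r+s)\,ds$. So Minkowski's inequality gives $\sup_t\|Dv^*\|_\rho\lesssim\rho^{-\beta-\eta}$. It remains to show that $z=v-v^*$, which solves the homogeneous equation, is zero.

Let $y$ be the convolution in time of $z$ with a function whose Fourier transform belongs to $C_c^\infty(\R\setminus\{0\})$. Put $Y_\pm=(\p_r\pm\p_t)y$ and $n(r)=\sup_t(|Y_+|+|Y_-|)$. Then
\[
(\p_r\mp\p_t)Y_\pm=\ell(\ell+1)r^{-2}y,\qquad\sup_t|y(t,r)|\lesssim n(r).
\]
The second bound holds because, on these frequencies, $\p_t^{-1}$ is convolution with an $L^1$ function. By the first equation, both $\|Y_\pm\|_\rho$ and $\|\p_rY_\pm\|_\rho$ tend to zero as $\rho\to\infty$, uniformly in $t$. Hence $n(r)\to0$. Integrating along characteristics from infinity gives $n(r)\lesssim\int_r^\infty s^{-2}n(s)\,ds$, so $n=0$ and $y=0$.

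Thus each bounded function $z(\cdot,r)$ has Fourier transform supported at the origin, and is therefore constant. It follows that $z=c_1r^{-\ell}+c_2r^{\ell+1}$. The time averages of $v$ vanish in the limit, so $|z|\lesssim r^{-\lambda}$. Since $\lambda>\ell$, we get $z=0$.
\end{proof}

\subsubsection{Step 3: Decay to infinite order}

We return to $v=\varrho w$. Suppose that $\sup_t\|Dv\|_\rho\lesssim\rho^{-\beta}$ for some $\beta\ge1/2$. By \eqref{short} this holds for $\beta=1/2$, and it implies $\sup_t\|\cl Lv\|_\rho\lesssim\rho^{-1-\beta-\eta}$.

Let $\ell_0$ be the least integer with $\ell_0+\frac12\ge\beta+\frac\eta2$. Lemma \ref{high} applies to every time translate of the part of $v$ of degree at least $\ell_0$. Lemma \ref{low} applies to each of the finitely many remaining coefficients. Indeed, the term $\ell(\ell+1)(r^{-2}-\varrho^{-2})v$ may be included in $f$, and the time averages of $w$ tend to zero because $u$ is bounded. So $\beta$ may be replaced by $\beta+\eta/16$, and by iteration the estimate holds for every $\beta$.

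In particular $\|w\|_{L^6(r\ge\rho)}$ decays faster than every power of $\rho$. By interpolation with the $C^{2,1/2}$ bound, $w$ and $\p w$ decay pointwise faster than every power of $r$, uniformly in $t$ and $h$. Interpolating in time, we find that $\p_tu$ and $\p_t^2u$ do so as well. Equation \eqref{ueq} therefore gives
\[
|\Delta_gu|\lesssim r^{-\gamma}|\nabla u|^2+r^{-10}\qquad\text{for }r\ge1 .
\]
Apply the interior gradient estimate for $\Delta_g$ on balls of radius $r/2$. It shows that $|\nabla u|\lesssim r^{-\alpha}$ implies
\[
|\nabla u|\lesssim r^{-1-\gamma}+r^{1-\gamma-2\alpha}.
\]
Starting from $\alpha=3\gamma/5=0.57$, we obtain $\alpha=1.09$ and then $\alpha=1.95$. Inserting this in \eqref{weq}, we conclude that for every $r_0>0$,
\begin{align}\label{ineq}
|\cl Lv|\le C(r_0)\,r^{-3/2}|Dv|\qquad\text{for }r\ge r_0 .
\end{align}

\subsubsection{Step 4: Unique continuation to the throat}

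Fix $r_0>0$, and put $c=1+2/r_0$ and $\bar r=r+c$. Constants may now depend on $r_0$. Introduce hyperbolic coordinates by
\[
\bar r=e^s\cosh\theta,\qquad t=e^s\sinh\theta,
\]
and let $e^{s_0}=r_0+c$. The region $s\ge s_0$ is contained in $r\ge r_0$. Integrals are now taken with respect to $ds\,d\theta\,d\om$.

\begin{lem}\label{carl}
If $f\in C^2$ is compactly supported in $s\ge s_0$ and $\tau\ge4$, then
\[
\tau\int e^{(2\tau+4)s}\,\bar r^{-3}|Df|^2\lesssim\int e^{(2\tau+4)s}|\cl Lf|^2 .
\]
\end{lem}

\begin{proof}
We have $-e^{2s}\cl L=\p_s^2-\p_\theta^2+W\Delta_\om$, with $W=e^{2s}/\varrho^2$. Since $\p_sr=\bar r$ and $cr\ge2$,
\[
-\p_sW=2W\,\frac{cr-a^2}{\varrho^2}\gtrsim\frac W{\bar r}.
\]
Put $\psi=e^{\tau s}f$ and
\[
H=-e^{(\tau+2)s}\cl Lf=\psi_{ss}-2\tau\psi_s+\tau^2\psi-\psi_{\theta\theta}+W\Delta_\om\psi .
\]
Pairing with $-\psi_s$ gives $-\int H\cdot\psi_s=\int2\tau|\psi_s|^2-\frac12(\p_sW)|\nabla_\om\psi|^2$. Hence
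\begin{align}\label{ca1}
\int\tau|\psi_s|^2+\frac W{\bar r}|\nabla_\om\psi|^2\lesssim\frac1\tau\int|H|^2 .
\end{align}
Next we pair with $\psi/\bar r$. The function $1/\bar r=e^{-s}\operatorname{sech}\theta$ satisfies $\p_s(1/\bar r)=-1/\bar r$ and $|\p_\theta^2(1/\bar r)|\le1/\bar r$. Integration by parts gives
\begin{align}\label{ca2}
\int\frac1{\bar r}\Big(|\psi_\theta|^2+(\tau^2-\tau)|\psi|^2\Big)\le\int\frac1{\bar r}\Big(|\psi_s|^2+W|\nabla_\om\psi|^2+|\psi||H|\Big).
\end{align}
Since $\bar r\ge1$, \eqref{ca1} and \eqref{ca2} imply
\[
\tau\int\frac{e^{2\tau s}}{\bar r}\Big(|f_s|^2+|f_\theta|^2+|f|^2+W|\nabla_\om f|^2\Big)\lesssim\int|H|^2 .
\]
Finally, $\p_s\pm\p_\theta=(\bar r\pm t)(\p_r\pm\p_t)$, with $\bar r\pm t\ge e^{2s}/(2\bar r)$ and $\bar r\ge e^s$. So the expression in parentheses is at least a constant times $e^{4s}\bar r^{-2}|Df|^2$.
\end{proof}

Let $s_1>s_0$. Let $f$ be the product of $v$ with a smooth function of $s$ which equals $0$ for $s\le s_0$ and $1$ for $s\ge s_1$. By Step 3, $Df$ and $\cl Lf$ decay faster than every power of $\bar r=e^s\cosh\theta$. So Lemma \ref{carl} applies to $f$, by truncation. For large $\tau$, \eqref{ineq} lets us absorb the part $s\ge s_1$ of the right side. This leaves
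\[
\tau e^{2\tau s_1}\int_{s\ge s_1}e^{4s}\,\bar r^{-3}|Dv|^2\le Ce^{2\tau s_1},
\]
with $C$ independent of $\tau$. Letting $\tau\to\infty$ and then $s_1\to s_0$ shows that $v(0,r,\om)=0$ for $r>r_0$. The origin of time, $r_0$ and $h$ were arbitrary, so $\p_tu=0$. This proves Proposition \ref{static}.\qed

\subsection{Proof of Proposition \ref{flat}}

Suppose that the proposition is false, and let $U$, $\xi$ and $\mathbf v$ be given by Proposition \ref{crit}. We show that in a suitable inertial frame the world line is bounded.

\subsubsection{Step 1: The rest frame}

Apply the Lorentz boost of velocity $\mathbf v$. The boosted map is a wave map bounded in $C^{2,1/2}$. The graph of $\xi$ becomes the graph of a new world line, whose asymptotic velocity is zero. The function $d$ is comparable to one plus the Euclidean distance to this graph, so the first bound in \eqref{loc} persists.

The second bound persists as well. After a translation, a time slice of the new frame is the plane $t=\mathbf v\cdot x$, and it meets the world line at the origin. Its part $|x|\ge R$ lies in the domain of dependence of $\{t=0,\ |x|\ge(1-|\mathbf v|)R\}$. The energy flux through the plane controls $|\p u|^2$, so the energy inequality gives the claim.

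We keep the notation $U,u,\xi$ in the new frame. Lemma \ref{com} applies with $x(t)=\xi(t)$ and $m(R)\lesssim\la R\ra^{-1}$. Since $\xi(t)/t\to0$, it gives
\begin{align}\label{log}
\mathbf P=0,\qquad|\xi(t)-\xi(t')|\lesssim\log(2+|t-t'|).
\end{align}

\subsubsection{Step 2: The center is bounded}

Fix $t_0$, and use polar coordinates centered at $\xi(t_0)$. Write $u=u_0+u_1$, where $u_0$ is the spherical mean of $u$. Let $R$ be large, $|t-t_0|\le R^2$ and $\rho\ge(\log R)^2$. By \eqref{log}, the region $r\ge\rho$ is contained in $d\ge\rho/2$. So \eqref{loc}, \eqref{interp} and \eqref{ueq} give
\[
\|\p u\|_{L^2(r\ge\rho)}\lesssim\rho^{-1/2},\qquad\|\Box u\|_{L^2(r\ge\rho)}\lesssim\rho^{-2-\eta}.
\]
We apply Lemma \ref{high} to $ru_1$, with $a=0$, $\beta=1/2$ and $\ell_0=1$. This gives, uniformly in $t_0$,
\[
\|\p u_1(t_0)\|_{L^2(R\le r\le2R)}\lesssim R^{-1/2-\eta/16}.
\]
Consider the truncated first moment
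\[
Y_L(t_0)=\int\zeta(y/L)\,y\,e(t_0,\xi(t_0)+y)\,dy .
\]
By \eqref{ecomp}, $2e=|\p u_0|^2+O\big(|\p u_1|(|\p u|+|\p u_0|)+|u||\p u|^2\big)$. The radial function $|\p u_0|^2$ does not contribute to $Y_L$. On the annulus $|y|\simeq R$, the other terms contribute $O(R^{-\eta/16}+R^{-\gamma})$. Hence $Y_L(t_0)$ is bounded, uniformly in $L$ and $t_0$.

Normalize $\xi(0)=0$, fix $t$, and let $L\to\infty$. By \eqref{XL} and $\mathbf P=0$, we have $X_L(t)-X_L(0)\to0$. Also $X_L(0)=Y_L(0)$, and
\[
X_L(t)=Y_L(t)+E\xi(t)+O\big(|\xi(t)|\,m(L/2)\big).
\]
Therefore $|\xi(t)|\lesssim1$ for all $t$.

\subsubsection{Step 3: Conclusion}

Now $d\simeq\la x\ra$, so Proposition \ref{static} shows that $U$ is static. Its stress tensor $\la\p_iU,\p_jU\ra-\frac12\delta_{ij}|\nabla U|^2$ is divergence free. Testing it against $\zeta(x/L)x$ and letting $L\to\infty$ gives $\int|\nabla U|^2=0$. This contradicts the choice of $U$.\qed

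\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
\emph{Step 1: Uniform smallness on the ends.} We claim that on each end
\begin{align}\label{small}
\sup_{t\ge0,\ r\ge R}|u|\to0\quad\text{as }R\to\infty .
\end{align}
Otherwise $|u(t_n,x_n)|\ge\e>0$ for some $t_n\ge0$ and $|x_n|\to\infty$. The function $u$ is Lipschitz, and at each fixed time it vanishes at infinity. So $t_n\to\infty$. Lemma \ref{lim}(2) then produces a nonconstant nonradiative wave map on $\R^{1+3}$, contrary to Proposition \ref{flat}.

\emph{Step 2: Convergence to harmonic maps.} By \eqref{small} and the Lipschitz bound, $\{U(t):t\ge0\}$ is precompact in the uniform topology. Its $\om$--limit set $\Omega$ is therefore nonempty, compact and connected.

Let $t_n\to\infty$. By Lemma \ref{lim}(1), a subsequence of $U(t_n+\cdot)$ converges in $C^2_{loc}$ to a nonradiative wave map. If $\M=\R^3$, it is constant by Proposition \ref{flat}. On the wormhole it inherits \eqref{small}, so Lemma \ref{decay} and Proposition \ref{rad} give \eqref{hyp} on both ends. By Proposition \ref{static}, it is static.

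Thus $\Omega$ consists of finite energy harmonic maps, and $\p_tU(t)\to0$ locally uniformly. By \eqref{small} and \eqref{interp}, $\p_tU(t)\to0$ uniformly. Choose $Q_t\in\Omega$ closest to $U(t)$ in the uniform norm. Interpolation with the $C^2$ bound proves part (1).

\emph{Step 3: The radiation.} Assume that $|\p U(0)|\lesssim\la r\ra^{-2}$, and fix an end. Then $|\tu(0)|\lesssim\la x\ra^{-1}$. By Kirchhoff's formula, the free wave $z_-$ of Lemma \ref{rep} satisfies
\[
|z_-(t,x)|\lesssim\frac1t\int_{|y-x|=t}\la y\ra^{-2}+\frac1{t^2}\int_{|y-x|=t}\la y\ra^{-1}\lesssim\la x\ra^{-\gamma}.
\]
Indeed, the middle expression is $O(\la x\ra^{-1})$ if $t\le\la x\ra/2$, and $O(t^{-1}\log(2+t))$ otherwise. By \eqref{small} and Lemma \ref{decay}, \eqref{dec} holds for $t\ge0$ with $\xi=0$. So Proposition \ref{rad} applies to $F$.

The function $u_b=\tu-z_+$ has the two representations
\[
u_b=G_+F=G_-F+(z_--z_+).
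\]
The first, with \eqref{somm}, controls $\nabla u_b-\om\,\p_tu_b$. The second, with \eqref{somm} and \eqref{free}, controls $\nabla u_b+\om\,\p_tu_b$ as $t\to\infty$. Hence
\[
\limsup_{t\to\infty}\|\p u_b(t)\|_{L^2(r\ge R)}\lesssim R^{-1/2}.
\]
Let $\Psi$ be a smooth extension of $\Phi^{-1}$ to the ambient space, and let $Z=d\Psi(0)z_+$, which is a free wave. Since $\p U=d\Psi(0)\p u+O(|u||\p u|)$, we obtain
\begin{align}\label{tail}
\limsup_{t\to\infty}\|\p U(t)-\p Z(t)\|_{L^2(r\ge R)}\lesssim R^{-1/2}.
\end{align}
By \eqref{free}, $\p Z\to0$ in $L^2_{loc}$. So \eqref{tail} and Fatou's lemma give $\|\nabla Q\|_{L^2(r\ge R)}\lesssim R^{-1/2}$, uniformly in $Q\in\Omega$. On bounded regions we use part (1). Letting $R\to\infty$, we conclude that
\[
\p U(t)=(0,\nabla Q_t)+\sum_{\text{ends}}\p(\chi Z)(t)+o_{L^2}(1).
\]
This proves Theorem \ref{t2}.

On the wormhole, it remains to replace each $\chi Z$ by a solution of $\Box_g\varphi=0$. If $Z$ has smooth compactly supported data, then $\|\Box_g(\chi Z)(t)\|_{L^2}\lesssim t^{-2}$ for large $t$. Duhamel's formula from $t=\infty$ gives a solution $\varphi$ with $\|\p(\varphi-\chi Z)(t)\|_{L^2}\to0$. By Hardy's inequality, $\|\p(\chi Z)\|_{L^2(\M)}\lesssim\|\p Z\|_{L^2(\R^3)}$, so the general case follows by density. Adding the contributions of the two ends gives $\varphi_L$ and proves Theorem \ref{t1}.
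\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
A time--periodic wave map with $\p U\in C_tH^3$ is bounded. Then $\|\p_tU(t)\|_{L^\infty}$ is periodic and tends to zero, so $U$ is static. On $\R^{1+3}$ it is constant by Theorem \ref{t2}. This proves (1).

The first claim in (2) holds because $\Omega$ is connected. Suppose that $N$ has nonpositive curvature, and let $Q$ be a finite energy harmonic map with the given limits at the ends. Since $\M$ is simply connected, $Q$ lifts to the universal cover of $N$, and the lift has a limit at each end. Let $\sigma:[-\pi/2,\pi/2]\to\tilde N$ be the geodesic joining these limits. The function $\arctan r$ is harmonic on $\M$, so $\sigma(\arctan r)$ is a harmonic map. Its distance from the lift of $Q$ is subharmonic \cite{SY} and vanishes at both ends, so the two maps coincide. Finally, the geodesics joining two given points of $N$ form a discrete set.
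\end{proof}

\end{document}
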